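\documentclass[11pt]{article}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}

\numberwithin{equation}{section}
\numberwithin{definition}{section}
\numberwithin{lemma}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\hat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\hp}{\hat\partial}

\begin{document}

\title{Quasiconformal Rigidity of Polyhedral Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The discrete uniformization theorem assigns to a polyhedral surface a Riemann surface with marked points, which depends only on its PL conformal class. We show that this assignment is stable, with absolute constants. If two PL conformal classes differ by an $e^t$-quasiconformal map, then their uniformizations differ by a vertex preserving $K$-quasiconformal map with $\log K\le C/\log(1+1/t)$. The order of this bound is optimal both as $t\to0$ and as $t\to\infty$. The surfaces may have any genus and infinitely many vertices, and no bound on angles or degrees is assumed. We also give an intrinsic criterion for a polyhedral plane to be uniformized by $\C$ rather than by the disk. The proof counts the \emph{coincidences} of two convex surfaces in hyperbolic space, and yields a uniform H\"older version of Pogorelov's rigidity theorem.
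\end{abstract}

\section{Introduction}
\subsection{PL quasiconformal}

An orientation preserving homeomorphism $F$ between Riemann surfaces is $K$-quasiconformal if it has locally square integrable derivatives with
\begin{equation}
|F_{\bar z}|\le \frac{K-1}{K+1}\,|F_z| .
\end{equation}
We write $K(F)$ for the least such $K$. These maps measure how far apart two conformal structures are, and by the theory of Ahlfors and Bers~\cite{AB} the classical uniformization depends continuously on the structure in this sense. We prove a counterpart for polyhedral surfaces.

A \emph{polyhedral surface} $P$ is a connected oriented surface without boundary, glued from Euclidean triangles which form a locally finite Delaunay triangulation (see~\cite{LLRZ}). Luo~\cite{Luo} calls two edge length functions on the same triangulation PL conformal if $\tilde\ell_{ij}=e^{w_i+w_j}\ell_{ij}$ for a function $w$ on the vertices. Such a change preserves the length cross ratio
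$$c_{ij}=\frac{\ell_{il}\,\ell_{jk}}{\ell_{ik}\,\ell_{jl}}$$
of the edge between the triangles $ijk$ and $ilj$. Following Bobenko, Pinkall and Springborn~\cite{BPS}, replace every triangle by an ideal hyperbolic triangle and glue these with shears $\log c_{ij}$. The result is a hyperbolic surface $P^*$ with a cusp at each vertex. Its isometry class is the PL conformal class of $P$, in the form which allows the triangulation to change~\cite{GLSW}. We always assume that $P^*$ is complete. This holds if $P$ is closed, and more generally if its empty disks have bounded diameters~\cite{LLRZ}.

\begin{definition}
A PL $K$-quasiconformal map from $P$ to $P'$ is a $K$-quasiconformal homeomorphism $f:P^*\to P'^*$.
\end{definition}

Such a map matches the cusps, and so it matches the vertices. The two triangulations need not be isomorphic.

We next recall the discrete uniformization. A \emph{model} is a pair $(U,V)$, where $U$ is $\Ch$, $\C$ or the unit disk $\D$, and $V$ is a closed discrete subset of $U$. We require $V$ to have at least three points, and to be infinite unless $U=\Ch$. Put $\Omega=U\setminus V$. The \emph{dome} $S$ of the model is the boundary of the convex hull of $\Ch\setminus\Omega$ in the hyperbolic space $\Hy$. The boundary of a two-dimensional convex set always means its double. In its path metric the dome is a complete hyperbolic surface~\cite{EM}. We use the following known results.
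\begin{itemize}
\item[(E)] Suppose a complete hyperbolic surface of genus zero has either finitely many ends, all of them cusps, or infinitely many ends, all but one of them cusps. Then it is isometric to the dome of a model (Rivin~\cite{Riv}, Luo and Wu~\cite{LW}).
\item[(U)] An orientation preserving isometry between the domes of two models is induced by a unique M\"obius transformation (Rivin~\cite{Riv}, Luo, Luo and Rao~\cite{LLR}, Zhao~\cite{Zh}).
\end{itemize}
Apply them to $\tilde P^*$, where $\tilde P$ is the universal cover of $P$. This gives a model $(U,V)$ on which $\pi_1(P)$ acts as a M\"obius group $\Gamma$. The Riemann surface $\cR(P)=U/\Gamma$, with the vertex set $V/\Gamma$, is the \emph{discrete uniformization} of $P$. See \cite{Fi,GLSW,GGLSW} for closed surfaces, and Luo, Luo, Rao and Zhao~\cite{LLRZ} for the general case. Since only $P^*$ is involved, our results apply equally to surfaces glued from hyperbolic or spherical triangles.

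\subsection{Problem and main results}

Wu, Gu and Sun~\cite{WGS} proved that a uniformly acute hexagonal triangulation of $\C$ with all length cross ratios equal to $1$ is regular. Statement (U) is the general form of that rigidity. It gives no information when the two PL conformal classes are merely close, and we ask the following.

\medskip
{\it If two polyhedral surfaces are PL $K$-quasiconformal, are their uniformizations $K'$-quasiconformal, where $K'$ depends on $K$ alone and tends to $1$ with $K$?}
\medskip

The answer is yes, and we determine the order of the best bound.

\begin{theorem}\label{thm:main}
There are absolute constants $C,\alpha>0$ with the following property. For any PL $e^t$-quasiconformal map $f$ from $P$ to $P'$, where $t>0$, there is a quasiconformal homeomorphism $F:\cR(P)\to\cR(P')$ which agrees with $f$ on the vertices and satisfies
\begin{itemize}
\item[(1)] $\log K(F)\le C/\log(1+1/t)$, and
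\item[(2)] $\log K(F)\le Ct^\alpha$, if $t\le1$ and $P^*$ has no closed geodesic shorter than $t^\alpha$.
\end{itemize}
The order of the bound (1) is optimal as $t\to0$ and as $t\to\infty$.
\end{theorem}

The maps $F$ and $f$ induce the same isomorphism between the fundamental groups of the unpunctured surfaces. We do not claim that they are homotopic relative to the vertices, because our construction untwists $f$ around very short geodesics. In the setting of~\cite{WGS} the theorem reads as follows.

\begin{corollary}\label{cor:hex}
Suppose all length cross ratios of a hexagonal Delaunay triangulation of $\C$ lie in $[e^{-t},e^t]$, where $0<t\le1$. Then an $\exp(Ct^\alpha)$-quasiconformal homeomorphism of $\C$ takes each vertex of the regular triangulation to the corresponding vertex of the given one.
\end{corollary}

Along the way we solve the type problem for the discrete uniformization. For circle packings the type problem was solved by He and Schramm~\cite{HS2}.

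\begin{theorem}\label{thm:type}
Let $P$ be simply connected and non-compact. Then $\cR(P)=\C$ if and only if $P^*$ has no Green's function.
\end{theorem}

If all triangles of $P$ are equilateral, the conformal map from an ideal triangle to an equilateral one respects the gluing. So in this case the discrete type of $P$ equals its classical conformal type.

The main step towards Theorem~\ref{thm:main} concerns general convex surfaces. Let $Q\subset\Hy$ be a closed convex set of dimension at least two, and let $X\subset\Ch$ be its set of ideal points. Then $\hp Q=\partial Q\cup X$ is a topological sphere, which we orient by the outer normal. We write $d$ for the distance in $\Hy$.

\begin{theorem}\label{thm:convex}
Let $f:\hp Q\to\hp Q'$ be an orientation preserving homeomorphism which maps $\partial Q$ onto $\partial Q'$. Assume that
\begin{itemize}
\item[(1)] $f$ changes the lengths of curves in $\partial Q$ by a factor between $(1+\eps)^{-1}$ and $1+\eps$, where $0<\eps\le1$, and
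\item[(2)] the graph of $f|_X$ lies in countably many rectifiable curves in $\Ch\times\Ch$.
\end{itemize}
If $x$ and $y$ are joined by a path of length at most $R$ in $\partial Q$, then
$$|d(f(x),f(y))-d(x,y)|\le C(R)\,\eps^{1/18},$$
where $C(R)$ depends only on $R$.
\end{theorem}

Condition (2) is automatic when $X$ is countable. For compact $Q$, letting $\eps\to0$ gives Pogorelov's rigidity theorem~\cite{Pog} in $\Hy$, which our proof of Theorem~\ref{thm:convex} does not use. We have not optimized the exponents; the proof of Theorem~\ref{thm:main} gives $\alpha=10^{-3}$.

The hexagonal rigidity of~\cite{WGS} was extended to Delaunay triangulations in \cite{LSW,DGM}. The rigidity theorems of \cite{LLR,Zh} are proved by reduction to Pogorelov's theorem in $\R^3$, and they concern exact isometries. Volkov~\cite{Vol} proved H\"older stability for compact convex surfaces in $\R^3$. Dular and Schlenker~\cite{DS} recently showed that convex co-compact hyperbolic $3$-manifolds are parametrized homeomorphically by the metric on the boundary of the convex core. The constants in their estimates depend on a compact subset of a fixed deformation space. Convergence theorems such as~\cite{GLW} compare the discrete uniformization with the classical one on fine meshes of controlled shape. Finally, Sullivan's theorem and its extensions \cite{EM,MM,BC} compare a domain with its dome quasiconformally when the injectivity radius is bounded below. Using that comparison twice gives a dilatation which depends on the injectivity radius and does not tend to $1$ as $t\to0$.

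Our plan of producing three fixed points where topology allows only two is borrowed from the fixed point index method of He and Schramm~\cite{HS1}. Here it is applied to nearest point projections, and combined with an average over the isometry group.

\section{Outline of the proof}

We write $A\lesssim B$ or $A=O(B)$ for an inequality with an absolute constant. In the proofs of Theorem~\ref{thm:convex} and Lemma~\ref{lemma:third} the constants may depend on $R$. Throughout, $\eps$ is sufficiently small; Theorem~\ref{thm:convex} is trivial otherwise. Let $G=PSL_2(\C)$. For $o\in\Hy$ we use the left invariant distance
$$\rho_o(g,\tilde g)=\max\{d(gp,\tilde gp): d(o,p)\le1\}$$
on $G$. Moving $o$ a bounded distance changes $\rho_o$ by a bounded factor.

Let $f$ be as in Theorem~\ref{thm:convex}. We recall some standard facts on the nearest point projection $\pi:\Hy\setminus Q\to\partial Q$ (see~\cite{EM}). If $Q$ is two-dimensional, $\pi(p)$ is taken on the sheet facing $p$. The map $\pi$ extends continuously to the ideal points and is the identity on $X$. Its fiber over $x\in\partial Q$ is the union of the outer normal rays at $x$. Put $r(p)=d(p,Q)$. For $s>0$ the set $Q_s=\{r\le s\}$ is convex with $C^{1,1}$ boundary. At the point $p$, the map $\pi$ divides lengths by at least $\cosh r(p)$. Hence $h=f\circ\pi$ is locally Lipschitz on $\Hy\setminus Q$, and
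\begin{equation}\label{eq:contract}
\|dh_p\|\le\frac{1+\eps}{\cosh r(p)} .
\end{equation}

\begin{definition}
A normal pair with foot $x\in\partial Q$ is a pair $(q,q')$ of points of $\Hy$ of one of two kinds.
\begin{itemize}
\item Outer: $q$ lies on an outer normal ray of $Q$ at $x$, and $q'=f(x)$. The height is $d(q,x)$.
\item Inner: $q=x$, and $q'$ lies on an outer normal ray of $Q'$ at $f(x)$. The height is $d(q',f(x))$.
\end{itemize}
A coincidence of $g\in G$ is a normal pair of positive height with $gq=q'$.
\end{definition}

The outer coincidences of $g$ are the fixed points of $g^{-1}h$. The inner ones are the outer coincidences of $g^{-1}$ for the map $f^{-1}$. We will see that their indices add up to $2$. By (\ref{eq:contract}) an index can be negative only at height $O(\sqrt\eps)$, and a small perturbation of $g$ removes all negative indices.

\begin{lemma}\label{lemma:two}
For any $o\in\Hy$ and $g_0\in G$, there is $g\in G$ with $\rho_o(g,g_0)\lesssim\sqrt\eps$ which has exactly two coincidences.
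\end{lemma}

Coincidences of larger height survive a perturbation.

\begin{lemma}\label{lemma:persist}
Let $4\sqrt\eps\le\lambda\le1$, and let $(q_i,q_i')$, $1\le i\le k$, be distinct coincidences of $g_0$ of height at least $\lambda$. If $d(gq_i,g_0q_i)\le\lambda^3/80$ for all $i$, then $g$ has $k$ distinct coincidences of height at least $3\lambda/4$, within distance $1$ of the given ones.
\end{lemma}

If $f$ changes the length of a chord, we can match three normal pairs.

\begin{lemma}\label{lemma:third}
Let $x_1,x_2$ be joined by a path of length at most $R$ in $\partial Q$, and suppose
$$\Delta=d(f(x_1),f(x_2))-d(x_1,x_2)\ge8\sqrt\eps .$$
Then there are $g_0\in G$ and three distinct normal pairs $(q_i,q_i')$ with $g_0q_i=q_i'$ and $d(x_1,q_i)\lesssim1$, of which the first two have height at least $\Delta/2$.
\end{lemma}

\noindent{\bf Proof of Theorem~\ref{thm:convex}.~~}
By symmetry it is enough to bound $\Delta$ from above, and we may assume $\Delta\ge8\sqrt\eps$. Take $g_0$ and the three pairs from Lemma~\ref{lemma:third}. Put $o=x_1$ and $\lambda=C_1\eps^{1/6}$. All points $q$ below lie in a fixed ball about $o$. If $C_1$ is large, Lemmas~\ref{lemma:two} and~\ref{lemma:persist} show that no element of $G$ has three coincidences of height at least $\lambda$ in this ball.

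Let $\mu=\min(\Delta/2,1)$, and suppose $\mu^3\ge C_2\lambda$ with $C_2$ large. Then the third pair has height less than $\lambda$. Let $x$ be its foot, and let $q$ be the point at distance $\lambda$ along an outer normal ray of $Q$ at $x$. We have $d(g_0q,f(x))\le2\lambda$. Composing $g_0$ with the translation from $g_0q$ to $f(x)$, we get $g_1$ with $g_1q=f(x)$ and $\rho_o(g_1,g_0)\lesssim\lambda$. So $g_1$ has a coincidence of height $\lambda$. By Lemma~\ref{lemma:persist} it has two more, of height at least $3\mu/4>\lambda$. This is a contradiction. Therefore $\mu\lesssim\lambda^{1/3}$, and $\Delta\lesssim\eps^{1/18}$. $\square$

\medskip
We return to domes. Filling in the cusps of a dome $S$ gives a simply connected Riemann surface $S\cup V$.

\begin{lemma}\label{lemma:type}
The surface $S\cup V$ is conformally equivalent to $U$. If $U=\D$, a conformal map $\D\to S\cup V$ extends to a homeomorphism $\overline\D\to S\cup V\cup\partial\D$.
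\end{lemma}

Removing a closed discrete set does not affect the existence of a Green's function, so Theorem~\ref{thm:type} follows from this lemma.

In the next four lemmas, $f:S\to S'$ is an orientation preserving $(1+\eps)$-bilipschitz homeomorphism between the domes of two models $(U,V)$ and $(U',V')$. It extends to a quasiconformal map $S\cup V\to S'\cup V'$. By Lemma~\ref{lemma:type} we have $U=U'$, and when $U=\D$ the map $f$ extends to a homeomorphism of $\partial\D$. According as $U=\Ch$, $\C$ or $\D$, put
$$X=V,\qquad X=V\cup\{\infty\},\qquad X=V\cup\partial\D\cup\{1/\bar v:v\in V\}.$$
Let $Q$ be the convex hull of $X$, and define $X'$ and $Q'$ likewise. In the first two cases $\partial Q=S$. In the third case every round disk missing $X$ lies in $\Omega$ or in its mirror image. So $\partial Q$ consists of $S$ and its mirror image, and we extend $f$ by reflection. The graph of a circle homeomorphism is rectifiable. Thus Theorem~\ref{thm:convex} applies in all cases. We write $d_S$ and $B_S(x,r)$ for the intrinsic distance and balls of $S$.

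\begin{definition}
An element $g\in G$ is a $\delta$-chart at $x\in S$ if $d(gy,f(y))\le\delta$ for all $y\in B_S(x,20)$.
\end{definition}

\begin{lemma}\label{lemma:chart}
For an absolute constant $C$, every point of $S$ has a $\delta$-chart with $\delta=C\eps^{1/288}$.
\end{lemma}

A chart takes the outside of $Q$ to the outside of $Q'$, in the following sense.

\begin{lemma}\label{lemma:side}
There is an absolute constant $\delta_0>0$ with the following property. If $z\in\Omega$ and $g$ is a $\delta_0$-chart at $x=\pi(z)$, then, seen from $x$, every point of $g^{-1}X'$ makes an angle of at least $\pi/4$ with $z$.
\end{lemma}

It remains to glue the charts, and we do this equivariantly. Let $\Gamma\subset G$ be a discrete torsion free group, possibly trivial, which preserves $(U,V)$. Suppose $f\circ\gamma=\gamma'\circ f$, where $\gamma\mapsto\gamma'$ is a homomorphism from $\Gamma$ to the M\"obius symmetries of $(U',V')$. Where $S$ is a thin tube, a chart is determined only up to a rotation about the tube. This is the source of the logarithm in Theorem~\ref{thm:main}.

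\begin{lemma}\label{lemma:slow}
Let $\eta=\delta^{1/3}$, with $\delta$ as in Lemma~\ref{lemma:chart}, and let $\omega=1/\log(1/\eta)$. There is a measurable family of $O(\eta)$-charts $g_x$ at the points $x\in S$, such that $g_{\gamma x}=\gamma'g_x\gamma^{-1}$ and
$$\rho_x(g_x,g_y)\lesssim\omega\qquad\text{whenever } d_S(x,y)\le2 .$$
If $S$ has no closed geodesic shorter than $C\eta$, for a suitable absolute constant $C$, the same holds with $\omega=\eta$.
\end{lemma}

\begin{lemma}\label{lemma:glue}
With $\omega$ as in Lemma~\ref{lemma:slow}, there is a quasiconformal homeomorphism $F:U\to U'$ such that $F=f$ on $V$, $F\circ\gamma=\gamma'\circ F$ for all $\gamma\in\Gamma$, and $\log K(F)\lesssim\omega$.
\end{lemma}

\noindent{\bf Proof of Theorem~\ref{thm:main}.~~}
An $e^t$-quasiconformal homeomorphism between complete hyperbolic surfaces is homotopic to an $e^{O(t)}$-bilipschitz diffeomorphism. This is the natural extension of Reimann and Thurston~\cite[Appendix B]{McM}, applied to Fuchsian groups. The homotopy does not change the matching of the cusps.

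Let $t\le t_0$, where $t_0$ is a small absolute constant. Replace $f$ by a $(1+\eps)$-bilipschitz map with $\eps=Ct$, and lift it to the domes of the universal covers of $P$ and $P'$. The map of Lemma~\ref{lemma:glue} descends to $F:\cR(P)\to\cR(P')$. Since $\eta$ is comparable to $t^{1/864}$, we obtain (1), and also (2) with $\alpha=10^{-3}$.

Let $t>t_0$. By interpolating its Beltrami coefficient, write $f$ as a composition of $m\lesssim t$ maps, each $e^{t_0}$-quasiconformal, between complete hyperbolic surfaces. Lift the intermediate surfaces to the universal cover of $P$. By (E) the lifts are domes of models, and after a reflection the orientations agree. By (U) the deck group acts on each model by M\"obius transformations. It is torsion free, and it is discrete because it acts properly on the dome. The previous paragraph applies to each of the $m$ maps. Composing, we get $\log K(F)\lesssim t$, which gives (1) and (2) for $t>t_0$.

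The optimality is proved in Section~\ref{sec:examples}. $\square$

\section{Properties of coincidences (Lemmas~\ref{lemma:two}, \ref{lemma:persist} and~\ref{lemma:third})}

\subsection{Proof of Lemma~\ref{lemma:two}}

We need two auxiliary lemmas. The first is the reason why our constants do not depend on $Q$.

\begin{lemma}\label{lemma:area}
For every $o\in\Hy$ and $s\ge0$ we have $\int_{\partial Q_s}e^{-2d(o,x)}\,dA(x)\le4\pi$.
\end{lemma}

Proof: Let $s>0$, and send $x\in\partial Q_s$ to the ideal endpoint of its outer normal ray. This map is injective and locally Lipschitz. In the visual metric from $x$, its differential at $x$ is the identity plus the shape operator, so its Jacobian is at least $1$ by convexity. In the visual metric from $o$ the Jacobian is therefore at least $e^{-2d(o,x)}$. The visual sphere has area $4\pi$. The case $s=0$ follows in the limit, since $\pi:\partial Q_s\to\partial Q$ is onto and does not increase lengths. $\square$

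\medskip
Suppose $h$ is differentiable at an outer coincidence $p$ of $g$, and put
$$J(p,g)=\det\big(I-(dg_p)^{-1}dh_p\big).$$
If $J(p,g)\neq0$, we call the coincidence \emph{regular}, and call the sign of $J(p,g)$ its \emph{index}. For inner coincidences use $f^{-1}$ and $g^{-1}$.

\begin{lemma}\label{lemma:index}
Suppose all coincidences of $g$ are regular, and $gx\ne f(x)$ for all $x\in\hp Q$. Then $g$ has finitely many coincidences, and their indices add up to $2$.
\end{lemma}

Proof: Replacing $Q$ by $gQ$, we may assume that $g$ is the identity. Use the Klein model, and let $\overline Q$ be the closure of $Q$ in $\R^3$. The map $u(x)=x-f(x)$ sends the sphere $\hp Q$ to $\R^3\setminus\{0\}$, so it has a degree. Put $\pi(p)=\pi(p/|p|)$ for $|p|>1$, and define
$$\Theta(p)=p-f(\pi(p)),\qquad p\in\R^3\setminus\overline Q .$$
There is no zero with $|p|>1$. There is none with $|p|=1$, because then $p\notin X$, so that $\pi(p)$ and $f(\pi(p))$ lie in $\Hy$. The zeros of $\Theta$ are thus the outer coincidences. Each is isolated, and its local degree is its index.

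As $p$ approaches $\overline Q$, the difference $p-\pi(p)$ tends to $0$ uniformly. So $\Theta$ has no zeros in a small Euclidean neighborhood of $\overline Q$. On the sphere bounding this neighborhood, $\Theta$ is homotopic to $u\circ\pi$ in $\R^3\setminus\{0\}$, and $\pi$ maps this sphere to $\hp Q$ with degree one. On a large sphere $\Theta$ has degree one. Hence there are finitely many outer coincidences, and their indices add up to $1-\deg u$.

For the inner coincidences $u$ is replaced by $-u\circ f^{-1}$. This map has degree $-\deg u$, because $f$ preserves the orientation and the antipodal map of the $2$-sphere reverses it. So the inner indices add up to $1+\deg u$. $\square$

\medskip
We now prove Lemma~\ref{lemma:two}. Choose $\tau_p\in G$ depending smoothly on $p\in\Hy$ with $\tau_po=p$, and identify the stabilizer of $o$ with $SO(3)$. Define the locally Lipschitz map
$$\Psi:(\Hy\setminus Q)\times SO(3)\to G,\qquad\Psi(p,k)=\tau_{h(p)}\,k\,\tau_p^{-1}.$$
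The points of $\Psi^{-1}(g)$ correspond to the outer coincidences of $g$.

Since $G$ is unimodular, its Haar measure can be normalized so that, for every $p$, the map $g\mapsto gp$ decomposes it into the hyperbolic volume and the invariant probability measures on the fibers. Varying $k$ moves $g=\Psi(p,k)$ along such a fiber and preserves its measure. If $p$ varies by a vector $v$, the relation $gp=h(p)$ shows that the image of the original point $p$ varies by $(dh_p-dg_p)v$. So the Jacobian of $\Psi$ is $|J(p,g)|$.

By Rademacher's theorem and the area formula, all outer coincidences of almost every $g$ are regular. The same holds for the inner ones. The set of $g$ with $gx=f(x)$ for some $x\in\hp Q$ is covered by countably many Lipschitz images of five-dimensional sets; for $x\in X$ this uses condition (2) of Theorem~\ref{thm:convex}. So Lemma~\ref{lemma:index} applies to almost every $g$.

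Let $\cB=\{g:\rho_o(g,g_0)\le\beta\}$, where $\beta\le1$. Its Haar measure is comparable to $\beta^6$. We claim that for each $p$,
\begin{equation}\label{eq:fiber}
\text{the measure of }\{k:\Psi(p,k)\in\cB\}\ \text{ is }\ O\big(\beta^3e^{-2d(o,p)}\big).
\end{equation}
Indeed, two elements of $\cB$ with the same value at $p$ differ by a rotation $\kappa$ about $p$ with $\rho_o(\kappa,\mathrm{id})\le2\beta$. If $d(o,p)\le1$, these rotations have measure $O(\beta^3)$. Otherwise $\kappa$ turns the direction from $p$ to $o$ by $O(\beta e^{-d(o,p)})$. Once $\kappa o$ is given, $\kappa$ is determined up to a rotation by an angle $O(\beta)$ about the line $po$. This proves (\ref{eq:fiber}).

If $J(p,g)<0$, then $(dg_p)^{-1}dh_p$ has a real eigenvalue larger than $1$. By (\ref{eq:contract}) this forces $r(p)\le\sqrt{2\eps}$ and $|J(p,g)|\le\eps(2+\eps)^2$. Let $N(g)$ be the number of outer coincidences of index $-1$. The area formula, (\ref{eq:fiber}) and Lemma~\ref{lemma:area} give
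$$\int_{\cB}N(g)\,dg\lesssim\eps\beta^3\int_0^{\sqrt{2\eps}}\!\int_{\partial Q_s}e^{-2d(o,p)}\,dA\,ds\lesssim\eps^{3/2}\beta^3 .$$
Inversion preserves the Haar measure, and $\rho_{g_0o}(g^{-1},g_0^{-1})=\rho_o(g,g_0)$. So the same bound holds for the inner coincidences.

Thus the mean number over $\cB$ of coincidences of index $-1$ is $O(\eps^{3/2}\beta^{-3})$. It is less than $1$ if $\beta$ is a large absolute multiple of $\sqrt\eps$. Then a set of $g\in\cB$ of positive measure has no coincidence of index $-1$. By Lemma~\ref{lemma:index} almost every such $g$ has exactly two coincidences. $\square$

\subsection{Proof of Lemma~\ref{lemma:persist}}

By symmetry we may consider only the outer coincidences. On the closed ball of radius $\lambda/2$ about $q_i$, the map $g^{-1}h$ has Lipschitz constant at most
$$\frac{1+\eps}{\cosh(\lambda/2)}\le1-\frac{\lambda^2}{20}.$$
It moves $q_i$ by $d(gq_i,g_0q_i)\le(\lambda^2/20)(\lambda/4)$. So it maps the closed ball of radius $\lambda/4$ into itself and has a fixed point there. The same Lipschitz bound for $g_0^{-1}h$ shows that distinct $q_i$ are more than $\lambda/2$ apart. Hence the new fixed points are distinct. $\square$

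\subsection{Proof of Lemma~\ref{lemma:third}}

Put $x_i'=f(x_i)$ and $d'=d(x_1',x_2')$. Choose unit speed outer normal rays $p_i(s)$ of $Q$ at $x_i$ and $p_i'(s)$ of $Q'$ at $x_i'$.

At $s=d'+1$ we have $d(p_1(s),p_2(s))>d'$. Otherwise the segment between these points would stay at distance at least $1$ from $Q$, and (\ref{eq:contract}) would give $d'\le(1+\eps)d'/\cosh1$. Since $d(p_1(s),p_2(s))\le d(x_1,x_2)+2s$, there is $a\in[\Delta/2,\,d'+1]$ such that the points $q_i=p_i(a)$ satisfy
$$d(q_1,q_2)=d' .$$
The first two normal pairs are $(q_1,x_1')$ and $(q_2,x_2')$.

Let $N\subset\partial Q$ be an open topological disk of intrinsic diameter $O(1)$ containing $x_1$ and $x_2$, for example a neighborhood of a shortest arc. Fix a large constant $L$. Let $M$ be the space of normal pairs of height at most $L$, together with their feet, for which the foot lies in $N$. Shrinking the height retracts $M$ to $N$, so $M$ is simply connected. Define $H=(H_1,H_2):M\to\R^2$ by
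$$H_i(q,q')=d(q,q_i)-d(q',x_i').$$
The first two pairs are zeros of $H$. If $(q_3,q_3')$ is a third zero, then the triangles $q_1q_2q_3$ and $x_1'x_2'q_3'$ are congruent. Some $g_0\in G$ takes one to the other, and the lemma follows.

Suppose there is no third zero. By (\ref{eq:contract}), $h$ is a strict contraction near $q_i$, so $H_i>0$ in a punctured neighborhood of $(q_i,x_i')$. Add to $H_i$ a nonnegative bump function which is supported in this neighborhood and positive at $(q_i,x_i')$. Now $H$ has no zeros in $M$. We will find a loop in $M$ along which $H$ winds around the origin.

For $|s|\le L$ let $\ell_i(s)\in M$ be $(p_i(s),x_i')$ if $s\ge0$, and $(x_i,p_i'(-s))$ if $s\le0$. The map $\pi:\partial Q_L\to\partial Q$ is a proper surjection with connected fibers, so the preimage of $N$ is connected. Hence $\ell_1(L)$ and $\ell_2(L)$ are joined in $M$ by a path of outer pairs of height $L$. If $L$ is large, $H_1$ and $H_2$ are positive along it. Likewise $\ell_1(-L)$ and $\ell_2(-L)$ are joined by a path of inner pairs along which $H_1$ and $H_2$ are negative. These two paths, together with $\ell_1$ and $\ell_2$, form the loop.

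Before the bump was added, $H_1(\ell_1(s))$ was $|s-a|$ for $s\ge0$ and $a-|s|$ for $s\le0$. So $H_1$ now vanishes on $\ell_1$ only at $s=-a$. In the triangle $x_1q_1q_2$ the angle at $q_1$ is at most $\pi/2$, by the convexity of $Q_a$. In the triangle $p_1'(a)\,x_1'\,x_2'$ the angle at $x_1'$ is at least $\pi/2$, by the convexity of $Q'$. The cosine law gives
$$\cosh d(x_1,q_2)\le\cosh a\,\cosh d'\le\cosh d(p_1'(a),x_2'),$$
that is, $H_2(\ell_1(-a))\le0$.

Therefore, going up $\ell_1$, the map $H$ passes from the third quadrant to the first without meeting the positive $H_2$-axis. By symmetry, going down $\ell_2$, it returns from the first quadrant to the third without meeting the positive $H_1$-axis. The winding number is $1$, which is impossible since $M$ is simply connected. $\square$

\section{Properties of the dome (Lemmas~\ref{lemma:type}, \ref{lemma:chart} and~\ref{lemma:side})}

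\subsection{Proof of Lemma~\ref{lemma:type}}

The case $U=\Ch$ is clear. Otherwise use the upper half-space model, whose Euclidean metric induces on $S$ a metric conformal to the hyperbolic one. Apply Lemma~\ref{lemma:area} with $o$ at height $r$ above $\zeta\in\C$. It shows that $S\cap\{|x-\zeta|<r\}$ has Euclidean area $O(r^2)$. Using the test metric $|dx|/|x-\zeta|$, we see that for $r_2\ge2r_1$ the curves on $S$ which cross the shell $r_1<|x-\zeta|<r_2$ have modulus $O(1/\log(r_2/r_1))$. Consequently the curves which tend to any one point of $\Ch$, including $\infty$, have modulus zero. If $U=\C$, this says that $S\cup V$ is parabolic.

If $U=\D$, we follow the usual proof of Carath\'eodory's theorem. The set $Y=S\cup V\cup\partial\D$ is a closed topological disk, and $S$ has finite Euclidean area. Let $\varphi$ be a conformal map from $\C$ or $\D$ onto $S\cup V$. As a map into $\R^3$ it has finite Dirichlet energy.

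If the domain were $\C$, the length-area argument would give arbitrarily large circles whose images have lengths tending to $0$. But a small Jordan curve in $Y$ bounds a small disk, while these curves surround $\varphi(\D)$. So the domain is $\D$. The same argument gives arbitrarily small circular crosscuts around any point of $\partial\D$ whose images are short. These images cut off small parts of $Y$. Hence $\varphi$ extends to a continuous map of $\overline\D$ onto $Y$ which is monotone on the boundary. It is not constant on any arc, because the curves tending to an arc have positive modulus. So it is a homeomorphism. $\square$

\subsection{Proof of Lemma~\ref{lemma:chart}}

Put $B=B_S(x,20)$. In the hyperboloid model, move both $x$ and $f(x)$ to the point $(1,0,0,0)$, and let $\bar y\in\R^3$ be the spatial part of a point $y$. Then
$$\bar y_1\cdot\bar y_2=\cosh d(x,y_1)\cosh d(x,y_2)-\cosh d(y_1,y_2).$$
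By Theorem~\ref{thm:convex}, on $B$ the map $f$ changes these inner products by $O(\eps^{1/18})$. So it changes the distances $|\bar y_1-\bar y_2|$ by $O(\eps^{1/36})$.

By a theorem of John (see~\cite{ATV}), a map from a subset of the unit ball of $\R^3$ to $\R^3$ which changes distances by at most $s\le1$ is within $O(\sqrt s)$ of a Euclidean isometry. Our map fixes the origin, so the isometry may be taken linear. It defines an isometry $g$ of $\Hy$, possibly orientation reversing, which is $\theta^4$-close to $f$ on $B$, where $\theta=C\eps^{1/288}$. If $B$ lies within $\theta$ of a plane, we compose $g$ with the reflection in this plane if necessary, and obtain a $3\theta$-chart.

Otherwise we claim that $g$ preserves the orientation. Replace $Q$ by $gQ$ and $f$ by $f\circ g^{-1}$, which is $\theta^4$-close to the identity on $B$. We must show that this new map preserves the orientations given by the outer normals. Use the Klein model centered at $x$. The convex hull of $B$ has width $\gtrsim\theta$, so it contains a ball of radius $\gtrsim\theta$. The concentric ball of half that radius lies in both $Q$ and $Q'$.

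Radial projection from its center identifies $\hp Q$ and $\hp Q'$ with the unit sphere, preserving the orientations. The inverse projection is $O(1/\theta)$-Lipschitz. Hence the image of $B$ contains a spherical disk of radius $\gtrsim\theta$. Our homeomorphism moves the points of this disk by $O(\theta^3)$, so it preserves the orientation. $\square$

\subsection{Proof of Lemma~\ref{lemma:side}}

The following lemma shows that certain points of a convex surface are intrinsically close. We will use it again in the next section.

\begin{lemma}\label{lemma:hit}
Let $x\in\partial Q$, and let $W$ be the open half-space beyond the support plane orthogonal to an outer normal ray at $x$. Let $w\in W$ and $q\in Q$ be within distance $1$ of $x$. Then the first point of $Q$ on the segment from $w$ to $q$ is within intrinsic distance $3$ of $x$.
\end{lemma}

Proof: The path from $x$ to $w$ and on to that point has length at most $3$, and its interior misses $Q$. Apply $\pi$ to it. $\square$

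\medskip
To prove Lemma~\ref{lemma:side} we may assume that $g$ is the identity. Use the Klein model centered at $x$, with $z$ at the north pole. Then $Q$ lies below the horizontal plane $\Pi$ through $x$. Suppose some point of $X'$ makes an angle less than $\pi/4$ with $z$. The ray from $f(x)$ to this point contains a point $q\in Q'$ with $|q|\le1/2$ and vertical coordinate at least $1/4$.

Apply Lemma~\ref{lemma:hit} to $Q'$ at $f(x)$. For $w\in W$ with $|w|\le1/2$, let $y(w)$ be the first point of $Q'$ on the segment from $w$ to $q$. It lies in $f(B_S(x,20))$, so it is at most $O(\delta_0)$ above $\Pi$. Since $q$ is higher, $w$ is also at most $O(\delta_0)$ above $\Pi$. As this holds for all such $w$, the plane $\partial W$ is $O(\delta_0)$-close to $\Pi$, with $W$ below it and $Q'$ above it.

If $w$ is within $O(\delta_0)$ of $\Pi$, then $|y(w)-w|\lesssim\delta_0$. So every point of the disk of radius $1/3$ about $x$ in $\Pi$ is within $O(\delta_0)$ of $f(B_S(x,20))$, and hence of both $Q'$ and $Q$. By convexity, over the disk of radius $1/4$, the upper boundary of $Q$ and the lower boundary of $Q'$ are graphs within $O(\delta_0)$ of $\Pi$. They contain $x$ and $f(x)$ respectively.

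The part of the first graph over the disk of radius $1/8$ has small slope, so it lies in $B_S(x,20)$. The map $f$ moves it by $O(\delta_0)$, and by connectedness maps it into the second graph. After vertical projection, $f$ is close to the identity and so preserves the orientation of $\Pi$. But the outer normal points up on the first graph and down on the second. So $f$ reverses the orientation, a contradiction. $\square$

\section{Gluing the charts (Lemmas~\ref{lemma:slow} and~\ref{lemma:glue})}

\subsection{Proof of Lemma~\ref{lemma:slow}}

Call $x\in S$ \emph{thin} if $B_S(x,10)$ lies within $\eta^2$ of a geodesic of $\Hy$, and \emph{thick} otherwise. Every $x\in S$ belongs to the convex hull of the points of $X$ on a support plane at $x$. In particular $S$ contains a geodesic ray of $\Hy$ starting at $x$.

If $y$ is thick, $B_S(y,10)$ therefore contains two points at distance $1$, and a third point at distance at least $\eta^2$ from the line through them. So any two $\delta$-charts $g,\tilde g$ at points of $B_S(y,10)$ satisfy
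\begin{equation}\label{eq:thick}
\rho_y(g,\tilde g)\lesssim\delta/\eta^2=\eta .
\end{equation}
We deal with the thin points in three steps.

\subsubsection{Thin points lie in tubes}

Let $x$ be thin, with geodesic $\ell$. Use the Klein model centered at $x$. Suppose $q\in Q$ has $|q|\le1/2$ and is at distance $D$ from $\ell$. Choose $w$ in the half-space $W$ of Lemma~\ref{lemma:hit}, with $|w|\le1/2$, at distance $\gtrsim1$ from a plane containing $\ell$ and $q$. The whole segment from $w$ to $q$ is at distance $\gtrsim D$ from $\ell$. By Lemma~\ref{lemma:hit} it meets $B_S(x,10)$, so $D\lesssim\eta^2$.

The rays from $x$ to the points of $X$ lie in $Q$. Hence, seen from $x$, the set $X$ lies in two disks of radius $O(\eta^2)$ about the ends of $\ell$. We call the resulting partition $X=X_-\cup X_+$ a \emph{neck}. A support plane at $x$ must contain points $a\in X_-$ and $b\in X_+$, and the geodesic $ab$ lies in $S$. Fix one such geodesic for each neck.

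Given a neck, use upper half-space coordinates in the source and in the target with $a=f(a)=0$ and $b=f(b)=\infty$. Let $x_s\in S$ be the point of the vertical axis at height $e^s$. Put
$$r_-=\max_{X_-}|z|,\qquad r_+=\min_{X_+}|z|,\qquad I=\{s\in\R:\ r_-/\eta\le e^s\le\eta r_+\}.$$
The \emph{tube} of the neck is $\{y\in\partial Q:\log|y|\in I\}$. Every thin point $x$ which gives this neck satisfies $r_-\lesssim\eta^2|x|$ and $|x|\lesssim\eta^2r_+$. So it lies in the tube, and $I$ has length at least $\log(1/\eta)$. Also $I\ne\R$, since $X$ has at least three points.

The set $Q$ misses the open half-balls over all disks in the annulus $r_-<|z|<r_+$. Hence, for $s$ within $30$ of $I$, the section $Q\cap\{|y|=e^s\}$ is a plane convex set of diameter $O(\eta)$. Its boundary curve $c_s$ has length $O(\eta)$, passes through $x_s$, and separates $X_-$ from $X_+$ in $\hp Q$. Seen from a point of $c_s$, the sets $X_\pm$ lie in two small and nearly opposite disks, so this point determines the neck. Thus different tubes are more than $10$ apart.

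If $I$ is bounded, each of $X_\pm$ has at least two points. In this case $c_s$ is homotopic in $S$ to a closed geodesic of length $O(\eta)$.

\subsubsection{Charts on a tube}

Suppose a closed curve of length $O(\eta)$ in $\partial Q'$ separates two points of $\hp Q'$. Then the geodesic between these points passes within $O(\eta)$ of every point of the curve. Otherwise, in the Klein model, a plane would strictly separate the geodesic from a ball containing the curve. This is impossible, because the part of $\hp Q'$ on one side of a plane is connected.

The curve $f(c_s)$ separates $0$ from $\infty$, so it lies within $O(\eta)$ of the vertical axis. The curve $f(c_{s+1})$ separates $f(x_s)$ from $\infty$, so it lies within $O(\eta)$ of the upward ray from $f(x_s)$. Consequently a $\delta$-chart at a point $x\in c_s$, where $s\in I$, takes the axis near $x$ to within $O(\eta)$ of the axis and preserves its direction. It is therefore $O(\eta)$-close in $\rho_x$ to a map
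\begin{equation}\label{eq:tube}
z\mapsto e^{\sigma(s)+i\phi}z,\qquad\text{where }\sigma(s)=\log|f(x_s)|-s,
\end{equation}
for some $\phi\in\R$. It also follows that $|\sigma(s)-\sigma(s')|\lesssim\eta$ if $|s-s'|\le2$. Rotations about the axis move $B_S(x,20)$ by only $O(\eta)$. So (\ref{eq:tube}) is an $O(\eta)$-chart at $x$ for \emph{every} $\phi$.

\subsubsection{Choice of the family}

Outside the tubes let $g_x$ be any $\delta$-chart, chosen measurably. On a tube let $g_x$ be the map (\ref{eq:tube}) with $s=\log|x|$ and $\phi=\phi(s)$, defined as follows. At each finite endpoint $s$ of $I$, take the value of $\phi$ given by a $\delta$-chart at $x_s$. If $I$ is a half-line, let $\phi$ be constant. If $I$ is bounded, choose the two values to differ by at most $\pi$, and interpolate linearly. The slope is at most $\pi/\log(1/\eta)$.

Let $d_S(x,y)\le2$. If both points lie in a tube, then $\rho_x(g_x,g_y)\lesssim\eta+|\phi'|$. If neither does, both are thick, and (\ref{eq:thick}) applies. If $x$ lies in a tube and $y$ does not, both are within distance $3$ of $x_s$ for an endpoint $s$ of $I$. We then compare $g_x$ with $g_{x_s}$ by the first case, and $g_{x_s}$ with $g_y$ by (\ref{eq:thick}). This proves the estimate. If $S$ has no closed geodesic shorter than $C\eta$, then every $I$ is a half-line, and the bound is $O(\eta)$.

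Finally, $\Gamma$ acts freely and properly on $S$. One part of each neck is a finite nonempty subset of $V$. An element of $\Gamma$ which preserves such a set, as well as $U$ and $V$, has finite order and so is trivial. Hence $\Gamma$ acts freely on the necks. We make the choices above for one tube in each orbit and on a measurable fundamental set outside the tubes, and extend by $g_{\gamma x}=\gamma'g_x\gamma^{-1}$. $\square$

\subsection{Proof of Lemma~\ref{lemma:glue}}

For $x\in S$, represent the maps $g_y$, $y\in B_S(x,2)$, by matrices in $SL_2(\C)$, with signs chosen so that $g_x^{-1}g_y$ has trace near $2$. Let $\hat g_x$ be the M\"obius transformation with matrix
$$\frac{\int_Sk(x,y)\,g_y\,dA(y)}{\int_Sk(x,y)\,dA(y)},\qquad k(x,y)=\max\{0,1-d_S(x,y)\}.$$
This average commutes with left and right multiplication by fixed matrices. In particular it is equivariant. Define
$$F(z)=\hat g_{\pi(z)}(z),\qquad z\in\Omega .$$

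We first bound the dilatation near a point $z_0\in\Omega$. After M\"obius changes in the source and the target, we may assume that $z_0=0$, that $x_0=\pi(z_0)$ is at height $1$ above $0$, and that $g_{x_0}=I$. Then $g_y=I+O(\omega)$ on $B_S(x_0,2)$. By the Bishop--Gromov inequality, the area of $B_S(x,2)$ is at most a constant times that of $B_S(x,1/2)$. So near $x_0$ the matrix $\hat g_x$ is $I+O(\omega)$ and is $O(\omega)$-Lipschitz in $x$. In particular it is invertible, and $\hat g_{x_0}$ is an $O(\omega)$-chart at $x_0$.

The set $Q$ lies outside the open unit half-ball. So for $z$ near $0$, the point at a small height $s$ above $z$ is at distance at least $\log(1/s)-O(1)$ from $Q$. By the contraction property of $\pi$, its projection is an $O(1)$-Lipschitz function of $z$. Letting $s\to0$, we see that $\pi:\Omega\to S$ is $O(1)$-Lipschitz near $0$. Hence $F(z)-z$ is $O(\omega)$-Lipschitz near $0$. So $F$ is locally bilipschitz and orientation preserving, with dilatation $1+O(\omega)$.

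Next we look at the boundary. Let $x=\pi(z)$. By Lemma~\ref{lemma:side}, seen from the point $\hat g_xx$, the point $F(z)$ makes an angle of at least $\pi/4$ with every point of $X'$. In particular $F(z)\notin X'$. Suppose $z$ tends to $\zeta\in\partial\Omega$. Then $x\to\zeta$, so $f(x)$ and $\hat g_xx$ tend to $f(\zeta)$. Fix a point of $X'$ other than $f(\zeta)$. The set of ideal points making an angle of at least $\pi/4$ with it shrinks to $f(\zeta)$. Therefore $F(z)\to f(\zeta)$.

The connected set $F(\Omega)$ misses $X'$ and accumulates at $V'$, so it lies in $\Omega'$. Thus $F:\Omega\to\Omega'$ is a proper local homeomorphism, that is, a covering of some finite degree $n$. It extends to a branched covering $U\to U'$ which equals $f$ on $V$, and each point of $V'$ has a single preimage.

Take a closed Jordan domain in $U'$ which contains exactly three points of $V'$, none of them on its boundary. Its preimage is connected and has Euler characteristic $n-3(n-1)$. It is planar with at most $n$ boundary curves, so $3-2n\ge2-n$. Hence $n=1$, and $F$ is a homeomorphism. Isolated points are removable for quasiconformal maps, so $K(F)=1+O(\omega)$ on $U$. $\square$

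\section{Optimality and the hexagonal case (Theorem~\ref{thm:main} and Corollary~\ref{cor:hex})}\label{sec:examples}

\subsection{Proof of the optimality in Theorem~\ref{thm:main}}

For $t\to0$, let $P$ be the double of a long Euclidean rectangle. Then $P^*$ is the dome of four concyclic points, which we normalize to $0,\kappa,1,\infty$ with $\kappa>0$ small. The geodesics $(0,\infty)$ and $(\kappa,1)$ are at distance $2\,\mathrm{arcsinh}\sqrt{\kappa/(1-\kappa)}$. So $P^*$ has a closed geodesic of length $O(\sqrt\kappa)$ around the cusps $0$ and $\kappa$.

The pair of pants containing these two cusps has an orientation preserving isometric involution which exchanges them. Join it to the identity by a half twist in the collar on the other side of the geodesic. This collar has modulus $\gtrsim1/\sqrt\kappa$. We get a PL $e^t$-quasiconformal map from $P$ to itself with $t=C\sqrt\kappa$.

Suppose $F:\Ch\to\Ch$ exchanges $0$ and $\kappa$ and fixes $1$ and $\infty$. Then $(F-\kappa)/(1-\kappa)$ fixes $0,1,\infty$ and sends $\kappa$ to $-\kappa/(1-\kappa)$. By Teichm\"uller's theorem~\cite{Ah}, $\log K(F)$ is at least the hyperbolic distance between these two points in $\C\setminus\{0,1\}$. Thus $\log K(F)\gtrsim1/\log(1/\kappa)\gtrsim1/\log(1/t)$.

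For $t\to\infty$, let $P_T=\C/(\mathbb Z+iT\mathbb Z)$ with one vertex, so that $\cR(P_T)=P_T$. By symmetry, $P_T^*$ is conformally a once punctured rectangular torus. Its short closed geodesic has length $2\,\mathrm{arcsinh}(1/T)$, so its conformal aspect ratio is comparable to $T$~\cite{Mas}. Hence $P_1$ and $P_T$ are PL $e^t$-quasiconformal with $t=\log T+O(1)$. Every quasiconformal map from $P_1$ to $P_T$ has $\log K(F)\ge\log T$. $\square$

\subsection{Proof of Corollary~\ref{cor:hex}}

Let $P$ be the regular triangulation and $P'$ the given one, with their vertices matched so as to preserve the orientation. The dome of a Delaunay triangulation of $\C$ is the union of the ideal triangles over its faces. So each of the two surfaces is its own uniformization.

The shears of $P^*$ vanish, and those of $P'^*$ are at most $t$ in absolute value. On each side of an ideal triangle, mark the foot of the perpendicular from the opposite vertex. In $P^*$, cut off the cusps along horocycles at distance $10$ from the marks. Since each vertex has degree $6$, we can do the same in $P'^*$ with distances between $10-6t$ and $10+6t$.

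Corresponding truncated triangles are related by $(1+O(t))$-bilipschitz maps which have constant speed on each of the six sides. These maps agree along the edges. Extend them to the cusp sectors $\{0\le u\le l,\ v\ge1\}$ of the upper half-plane by $(u,v)\mapsto(l'u/l,v)$, where $l$ and $l'$ are the lengths of the corresponding horocyclic arcs. This gives a PL $e^{O(t)}$-quasiconformal map from $P$ to $P'$.

The surface $P^*$ covers the modular orbifold, so its closed geodesics are longer than $1$. The corollary now follows from Theorem~\ref{thm:main}, by (2) for small $t$ and by (1) otherwise. $\square$

\end{document}
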